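\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amsthm}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\M}{\mathcal{M}}
\newcommand{\R}[1]{{\mathbb{R}}^{#1}}
\newcommand{\hess}[1]{\nabla\nabla #1}
\newcommand{\gt}{\tilde{g}}
\newcommand{\om}{\omega}
\newcommand{\one}{\mathbf{1}}
\newcommand{\C}{\mathcal{C}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[On axially symmetric shrinking solitons]{On axially symmetric shrinking gradient Ricci solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the complete shrinking gradient Ricci solitons of dimension $m+2\geq 4$ on which $SO(m+1)$ acts isometrically with principal orbits $S^m$. Up to covering, they are the standard solitons on $S^{m+2}$, $S^2\times S^m$, $\R{m+2}$, $\R{}\times S^{m+1}$ and $\R{2}\times S^m$. Nothing is assumed about the curvature, the topology, or the fixed points of the action.
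\end{abstract}
\maketitle

\section{Introduction}
A \emph{shrinking gradient Ricci soliton} is a connected Riemannian manifold $(\M,g)$ together with a smooth function $f$ and a constant $\lambda>0$ such that
\begin{equation}\label{eq:sol}
Rc(g)+\hess f=\lambda g.
\end{equation}
Kotschwar \cite{K1} proved that the round sphere, flat space and the round cylinder are the only complete rotationally invariant examples. His hypothesis reduces \eqref{eq:sol} to a system of ordinary differential equations. We show that rigidity persists under the next smaller rotation group, for which \eqref{eq:sol} remains a system of partial differential equations.

Let $m\geq 2$. We call $(\M^{m+2},g)$ \emph{axially symmetric} if $SO(m+1)$, or its double cover, acts on it isometrically with principal isotropy algebra the standard $\mathfrak{so}(m)$. The principal orbits are then round spheres, or real projective spaces, of codimension two. The action may have an axis of fixed points. Every rotationally invariant metric is axially symmetric.

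\begin{theorem}\label{thm:main}
Let $m\geq 2$, and let $(\M^{m+2},g,f,\lambda)$ be a complete, axially symmetric shrinking gradient Ricci soliton. Then its universal cover is isometric to
\begin{enumerate}
\item the sphere $S^{m+2}$ or the product $S^2\times S^m$,
\item the flat space $\R{m+2}$, or
\item one of the cylinders $\R{}\times S^{m+1}$ and $\R{2}\times S^m$.
\end{enumerate}
Each factor $S^k$ is round of radius $\sqrt{(k-1)/\lambda}$. The potential is constant in the first case. In the others it is $\lambda|z-z_0|^2/2+\mathrm{const}$, where $z$ is the Euclidean coordinate.
\end{theorem}

The theorem does not extend to spherical orbits of codimension three. For $3\leq m\leq 7$, B\"ohm \cite{Bo} found infinitely many Einstein metrics on $S^{m+2}$ which are invariant under $SO(3)\times SO(m)$. On the other hand, the symmetry need only be assumed locally, and when there is no axis the orbits may be replaced by arbitrary fibers.

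\begin{corollary}\label{cor:warp}
Let $m\geq 2$, and let $(\M^{m+2},g,f,\lambda)$ be a complete shrinking gradient Ricci soliton.
\begin{enumerate}
\item If some non-empty open subset of $\M$ is isometric to an open subset of a warped product with two-dimensional base and fiber the round $S^m$, then the conclusion of Theorem \ref{thm:main} holds.
\item If $(\M,g)=(B^2\times N^m,\,h+\om^2g_N)$ is a warped product and $f$ is a function on $B$, then $\om$ is constant.
\end{enumerate}
\end{corollary}

In dimensions two and three, all complete shrinking solitons are known (see \cite{H2}, \cite{BM}, \cite{NW}, \cite{CCZ}). In higher dimensions, Kotschwar's theorem is now part of the classification of shrinking solitons which are locally conformally flat (\cite{NW}, \cite{PW}, \cite{Z}), have harmonic Weyl tensor (\cite{FG}, \cite{MS}), or are Bach-flat \cite{CC}. An axially symmetric metric need have none of these properties.

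The results closest to ours are four-dimensional. Isenberg, Knopf, Ma and \v{S}e\v{s}um \cite{IKMS} proved that a shrinking soliton which is a warped product of $S^2$ over a complete non-compact surface is $\R{2}\times S^2$. This is the non-compact case of Theorem \ref{thm:main} with $m=2$ and no axis. Deng and Wang (\cite{DW1}, \cite{DW2}) classified the four-dimensional shrinking solitons of cohomogeneity one. In particular, they proved Buttsworth's conjecture \cite{Bu} that an $SO(2)\times SO(3)$-invariant soliton on $S^4$ is round. Theorem \ref{thm:main} shows that the factor $SO(2)$ can be dropped from that statement, and that its analog holds in every dimension.

The main step of the proof is to show that the curvature operator is non-negative. No general estimate of Hamilton--Ivey type (\cite{H2}, \cite{I}) can give this, since the Riemannian Schwarzschild metric is axially symmetric and Ricci-flat. We use instead a global property of shrinking solitons. After a conformal change, the space of principal orbits is a complete weighted surface. If it is non-compact, its Laplacian on two-forms has spectrum in $[2(m-1),\infty)$. This gap absorbs the worst terms in the elliptic system for the curvature, and serves as a substitute for the maximum principle. We then follow the strategy of B\"ohm and Wilking \cite{BW}, and confine the curvature to a continuous family of cones which ends among the non-negative operators. A compact orbit space without boundary is treated by a real form of Futaki's eigenvalue estimate \cite{Fu}.

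\section{The soliton equation on axially symmetric manifolds}

\subsection{The warped-product metric}
We pass to the universal cover. Thus $\M$ is simply connected, and $G=Spin(m+1)$ acts on it. After averaging over $G$, we may assume that $f$ is invariant.

We shall use the following general facts. The scalar curvature $R$ is non-negative \cite{Ch}. After adding a constant to $f$, one has \cite{H2}
\begin{equation}\label{eq:ham}
R+|\nabla f|^2=2\lambda f,\qquad \Delta_ff=(m+2)\lambda-2\lambda f,
\end{equation}
where $\Delta_f=\Delta-\nabla_{\nabla f}$. If $\M$ is non-compact, then $f$ is asymptotic to $\lambda r^2/2$, where $r$ is the distance from a point, and the volume of balls grows at most polynomially \cite{CZ}. The total volume is then infinite \cite[Lemma 6.3]{MW1}. In every case $f$ is proper, and all powers of $1+R$ are integrable against $e^{-f}dV$.

Let $\Sigma$ be the fixed point set of $G$, and let $\gt$ be the metric of the unit sphere $S^m$.

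\begin{lemma}\label{lem:structure}
The set $\Sigma$ is empty or a submanifold of codimension at least three. Its complement is equivariantly isometric to
\[
(B\times S^m,\ h+\om^2\gt),
\]
where $(B,h)$ is a simply connected surface and $\om\in C^\infty(B)$ is positive. Setting $\om=0$ on $\Sigma$ extends $\om$ continuously to $\M$.
\end{lemma}
\begin{proof}
Let $H=Spin(m)$. Every isotropy group contains a conjugate of $H$, and $\mathfrak{so}(m)$ is a maximal subalgebra of $\mathfrak{so}(m+1)$. So, off $\Sigma$, the identity component of every isotropy group is conjugate to $H$. The normal spheres of the submanifold $\Sigma$ contain $m$-dimensional orbits. Hence its codimension is at least $m+1$, and $\M\setminus\Sigma$ is simply connected.

Let $P$ be the fixed point set of $H$ in $\M\setminus\Sigma$. At $p\in P$, the group $H$ fixes no non-zero vector tangent to the orbit. It acts trivially on the normal plane, by the slice theorem, since all nearby orbits have the same dimension. Thus $P$ is a surface orthogonal to the orbits, and $(\gamma H,p)\mapsto\gamma p$ is a local diffeomorphism $G/H\times P\to\M\setminus\Sigma$. Each point has exactly two preimages, because $H$ has index two in its normalizer. The map is therefore a double covering, which must be trivial, and we take $B$ to be a component of $P$. The form of the metric follows from its invariance. Finally, $\om^2$ is a constant multiple of $\sum_i|X_i|^2$, where the $X_i$ are the Killing fields of an orthonormal basis of $\mathfrak{so}(m+1)$.
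\end{proof}

We identify invariant functions on $\M\setminus\Sigma$ with functions on $B$, and put
\[
\mu=m-1,\quad w=\log\om,\quad W=\nabla w,\quad F=f-mw,\quad d\nu=e^{-F}dA_h.
\]
On such functions $\Delta_f=\Delta_h-\nabla_{\nabla F}$, and $d\nu$ corresponds to a constant multiple of $e^{-f}dV$.

Let $K$ be the Gauss curvature of $h$, and set
\[
a=-\frac{\hess\om}{\om},\qquad L=\frac{1-|\nabla\om|^2}{\om^2}=\om^{-2}-|W|^2,
\]
where the Hessian is that of $h$. Let $a_1\leq a_2$ be the eigenvalues of $a$, with orthonormal eigenvectors $e_1,e_2$, and let $\{e_\alpha\}$ be an orthonormal frame tangent to the orbit. The curvature operator of $g$ is diagonal in this frame. The sectional curvatures of $e_1\wedge e_2$, $e_i\wedge e_\alpha$ and $e_\alpha\wedge e_\beta$ are $K$, $a_i$ and $L$, respectively. In particular, these functions are locally bounded on $\M$, even near $\Sigma$. We write
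\[
y=a_1+a_2,\qquad \rho=y+\mu L,\qquad\mbox{so that}\qquad R=2K+my+m\rho.
\]

The horizontal and vertical parts of \eqref{eq:sol} are
\begin{equation}\label{eq:red}
\hess f=(\lambda-K)h-ma,\qquad \langle\nabla f,W\rangle=\lambda-\rho,
\end{equation}
or, equivalently,
\begin{equation}\label{eq:redF}
Kh+\hess F=\lambda h+m\,dw\otimes dw,\qquad \Delta_fw=\mu\om^{-2}-\lambda.
\end{equation}

\begin{remark}\label{rem:dense}
If $w$ equals a constant $w_0$ on an open set, then $w-w_0$ satisfies a linear elliptic equation by \eqref{eq:redF}, and vanishes identically by unique continuation. Thus either $\om$ is constant or the set $\{W\neq 0\}$ is dense in $B$.
\end{remark}

\subsection{An elliptic system for the curvature}
Any function $u$ on $B$ satisfies $\dv\hess u-\nabla\Delta_hu=K\nabla u$. For $u=\om$ this gives $\dv a-\nabla y=(y-K)W-a(W)$. Taking $u=f$ and using \eqref{eq:red}, we obtain the first of the identities
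\begin{equation}\label{eq:grad}
\nabla K=K\nabla f+m\big((y-K)W-a(W)\big),\qquad \nabla L=2\big(a(W)-LW\big).
\end{equation}
The second follows from the definition of $L$.

We regard the curvature as a point $x=(K,a_1,a_2,L)$ of $\R{4}$. To each linear form $\Lambda$ on $\R{4}$ we associate a quadratic form $Q(\Lambda)$ and linear forms $T_1(\Lambda)$, $T_2(\Lambda)$. They depend linearly on $\Lambda$ and are given by
\begin{equation}\label{eq:table}
\begin{array}{c|c|c|c}
\Lambda & Q(\Lambda) & T_1(\Lambda) & T_2(\Lambda)\\ \hline
K & K^2+ma_1a_2 & m(a_2-K) & m(a_1-K)\\
a_1 & a_1^2+Ka_2+\mu La_1 & \mu(L-a_1) & K-a_1\\
a_2 & a_2^2+Ka_1+\mu La_2 & K-a_2 & \mu(L-a_2)\\
L & \mu L^2+|a|^2 & 2(a_1-L) & 2(a_2-L)
\end{array}
\end{equation}

\begin{lemma}\label{lem:system}
Fix $p\in B$, extend $e_1,e_2$ by parallel translation along the geodesics from $p$, and put $a_{ii}=a(e_i,e_i)$ and $W_i=\langle W,e_i\rangle$. Then, at $p$,
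\begin{equation}\label{eq:system}
\Delta_f\big[\Lambda(K,a_{11},a_{22},L)\big]=2\lambda\Lambda-2Q(\Lambda)-2T_1(\Lambda)W_1^2-2T_2(\Lambda)W_2^2.
\end{equation}
\end{lemma}
\begin{proof}
On a soliton, the evolution equation of the curvature \cite{H1} reads $\Delta_fRm=2\lambda Rm-2Q$. If $Rm$ is diagonal with sectional curvatures $K_{ij}$, then $Q$ is diagonal with entries $K_{ij}^2+\sum_{k\neq i,j}K_{ik}K_{jk}$. This gives the column $Q(\Lambda)$.

The tensor $Rm$ is built from $\gt$ and tensors on $B$. On such tensors, $\nabla_{e_\alpha}$ acts as the infinitesimal rotation $\Omega_\alpha v=\langle v,W\rangle e_\alpha-\langle v,e_\alpha\rangle W$. Hence $\Delta_fRm$ is obtained by applying $\Delta_h-\nabla_{\nabla F}$ to $K$, $a$ and $L$, and adding $\sum_\alpha\Omega_\alpha\cdot\Omega_\alpha\cdot Rm$. On a unit eigenvector $\xi\in\wedge^2$ with eigenvalue $\kappa$, the added term has the value
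\[
2\sum_\alpha\big(\langle Rm(\Omega_\alpha\xi),\Omega_\alpha\xi\rangle-\kappa|\Omega_\alpha\xi|^2\big).
\]
For distinct $\alpha,\beta,\gamma$ we have
\begin{gather*}
\Omega_\alpha(e_1\wedge e_2)=W_1\,e_\alpha\wedge e_2+W_2\,e_1\wedge e_\alpha,\\
\Omega_\alpha(e_1\wedge e_\beta)=W_1\,e_\alpha\wedge e_\beta,\qquad \Omega_\alpha(e_1\wedge e_\alpha)=-W_2\,e_1\wedge e_2,\\
\Omega_\alpha(e_\alpha\wedge e_\beta)=-W\wedge e_\beta,\qquad \Omega_\alpha(e_\beta\wedge e_\gamma)=0.
\end{gather*}
These give the last two columns.
\end{proof}

It will be convenient to replace $Q(\Lambda)$ by
\[
E(\Lambda)=Q(\Lambda)-(K+\mu L)\Lambda.
\]
Writing $d=a_2-a_1\geq0$, we have
\begin{equation}\label{eq:E}
\begin{gathered}
E(K)=ma_1a_2-\mu KL,\qquad E(a_1)=a_1^2+Kd,\qquad E(L)=|a|^2-KL,\\
E(y)=|a|^2,\qquad E(\rho)=m|a|^2-\mu KL.
\end{gathered}
\end{equation}

\subsection{The standard examples}
\begin{example}
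For the usual actions on the solitons of Theorem \ref{thm:main}, the curvature $x$ is constant. It is zero on $\R{m+2}$. On $S^{m+2}$, $\R{}\times S^{m+1}$, $\R{2}\times S^m$ and $S^2\times S^m$, it is a positive multiple of
\[
\one=(1,1,1,1),\qquad (0,0,1,1),\qquad (0,0,0,1),\qquad (\mu,0,0,1),
\]
respectively. The function $\om$ is constant in the last two cases only.
\end{example}
\begin{remark}
The Riemannian Schwarzschild metric on $\R{2}\times S^m$ satisfies \eqref{eq:red} with $f=0$ and $\lambda=0$, and has $a_1=a_2=-\mu L/2<0$. It also satisfies the bounds of Lemma \ref{lem:apriori} below. What fails for it is Proposition \ref{prop:gap}, because the integral \eqref{eq:infinite} is finite.
\end{remark}

\section{Proof of Theorem \ref{thm:main}}

We shall use the weighted form of the Bochner--Yano formula twice. On an oriented surface, let $J$ be rotation by a right angle and put $\dv_FY=e^F\dv(e^{-F}Y)$. Let $S_Y$ be the trace-free symmetric part of $\nabla Y$. If $Y$ has compact support, then
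\begin{multline}\label{eq:yano}
\int(\dv_FY)^2e^{-F}dA\\
=\int\Big(|S_Y|^2+\tfrac12(\dv Y)^2-\tfrac12(\curl Y)^2+(Rc+\hess F)(Y,Y)\Big)e^{-F}dA.
\end{multline}
Indeed, the first three terms on the right add up to $\nabla_iY_j\nabla_jY_i$, and the formula follows on integrating this by parts twice.

\subsection{The case of a compact base}

\begin{proposition}\label{prop:compact}
If $B$ is compact, then $\om$ is constant.
\end{proposition}
\begin{proof}
Suppose not. By \eqref{eq:ham}, $u=f-(m+2)/2$ satisfies $\Delta_fu=-2\lambda u$. In particular $\int u\,d\nu=0$, so we can solve $\Delta_h\chi=-ue^{-F}$. The field $Y=e^F\nabla\chi$ has $\dv_FY=-u$ and $\dv_FJY=0$. Replacing $Y$ by $JY$ interchanges $(\dv Y)^2$ and $(\curl Y)^2$. Adding \eqref{eq:yano} for $Y$ and for $JY$, and using \eqref{eq:redF}, we find
\[
\int u^2\,d\nu\geq\int(2\lambda+m|W|^2)|Y|^2\,d\nu.
\]
On the other hand,
\[
\int u^2\,d\nu=\int\langle Y,\nabla u\rangle\,d\nu\leq\int\Big(\lambda|Y|^2+\frac{|\nabla u|^2}{4\lambda}\Big)d\nu=\int\Big(\lambda|Y|^2+\frac{u^2}{2}\Big)d\nu.
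\]
Hence $|W||Y|\equiv0$. By Remark \ref{rem:dense}, $Y\equiv0$, so $f$ is constant and $Rc(h)-m\,\om^{-1}\hess\om=\lambda h$. By a theorem of Case, Shu and Wei \cite[Section 4]{CSW}, every positive solution $\om$ of this equation on a closed surface is constant. This is a contradiction.
\end{proof}

\subsection{Two pointwise estimates}
The next lemma is proved by a localization in the spirit of \cite{Ch}, with an additional factor to deal with the axis.

\begin{lemma}\label{lem:apriori}
We have $L\geq0$, that is, $|\nabla\om|\leq1$. Moreover, $K\geq-mL/2$.
\end{lemma}
\begin{proof}
Let $u\in C^\infty(B)$ be locally bounded on $\M$, and suppose that for some $c>0$
\begin{equation}\label{eq:ko}
\Delta_fu+2\langle\nabla u,W\rangle\geq2\lambda u+cu^2\quad\mbox{and}\quad L\geq-u\qquad\mbox{on }\{u>0\}.
\end{equation}
We claim that $u\leq0$. Put $\tau=1/(1+\om)$ and $\theta=\om/(1+\om)$. Then $\nabla\log\theta=\tau W$ and, by \eqref{eq:redF},
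\[
\Delta_f\log\theta\geq-\lambda-\tau(1-\tau)|W|^2.
\]
For large $A$, let $\eta=(1-f/A)_+^2$. By \eqref{eq:ham}, $|\nabla\eta|^2\leq C\eta/A$ and $\Delta_f\eta\geq-C/A$ on $\{\eta>0\}$, with $C$ independent of $A$.

If $\eta\theta u$ is somewhere positive, it attains its maximum in $B$, since $\theta$ vanishes on $\Sigma$. There $\nabla\log u=-\tau W-\xi$, where $\xi=\nabla\log\eta$, and so
\[
0\geq\Delta_f\log(\eta\theta u)\geq cu+\tau|W|^2+2(1-\tau)\langle\xi,W\rangle-2|\xi|^2+\frac{\Delta_f\eta}{\eta}.
\]
Since $|\nabla\om|^2\leq1+\om^2u$, we have $(1-\tau)|W|=|\nabla\om|/(1+\om)\leq1+\sqrt u$. Multiplying by $\eta$, we obtain $c\eta u\leq CA^{-1/2}(1+\sqrt{\eta u})$ at the maximum. Thus $\max(\eta\theta u)\leq CA^{-1/2}$, and the claim follows on letting $A\to\infty$.

For $u=-L$, equations \eqref{eq:grad} and \eqref{eq:system} give
\[
\Delta_fu+2\langle\nabla u,W\rangle=2\lambda u+2\mu u^2+2|a|^2.
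\]
So \eqref{eq:ko} holds, and $L\geq0$. For $u=-K-mL/2$, the same equations and \eqref{eq:red} give
\[
\Delta_fu+2\langle\nabla u,W\rangle=2\lambda u+2\Big(K^2+Ky+\frac m2y^2-\mu Lu-\lambda K\Big).
\]
Where $u>0$, we have $-K=u+mL/2\geq u$ and $\mu Lu\leq K^2/2$. Also $K^2+Ky+y^2\geq3K^2/4$. The expression in parentheses is thus at least $u^2/4$, and \eqref{eq:ko} holds again.
\end{proof}

\subsection{A spectral gap for a non-compact base}

\begin{proposition}\label{prop:gap}
If $B$ is non-compact, then every Lipschitz function $\varphi$ with compact support in $B$ satisfies
\begin{equation}\label{eq:gap}
\int\Big(|\nabla\varphi|^2+2(\lambda-K-\mu L)\varphi^2\Big)d\nu\geq(m-2)\int|W|^2\varphi^2\,d\nu.
\end{equation}
\end{proposition}
\begin{proof}
Consider the metric $\bar h=\om^{-2}h$. A divergent path in $B$ either has infinite $h$-length or tends to a point of $\Sigma$, where $\om=0$. Since $|\nabla\om|\leq1$, its $\bar h$-length is infinite in both cases. So $\bar h$ is complete.

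Next, we claim that
\begin{equation}\label{eq:infinite}
\int_Be^F\,dA_{\bar h}=\frac{1}{|S^m|}\int_{\M}e^f\om^{-2m-2}\,dV
\end{equation}
is infinite. If $p\in\Sigma$, then $\om\leq\operatorname{dist}(\cdot,p)$, and the integral diverges near $p$. If $\Sigma$ is empty, then $\M$ is non-compact and has infinite volume. In that case the integrand has a positive lower bound, because $f$ grows quadratically and $\om$ at most linearly.

By the formulas for a conformal change and \eqref{eq:redF},
\begin{align*}
Rc(\bar h)+\bar\nabla\bar\nabla F&=(K+\Delta_fw)h+\hess F+dw\otimes dF+dF\otimes dw\\
&=\mu\bar h+m\,dw\otimes dw+dw\otimes dF+dF\otimes dw.
\end{align*}
In the rest of this paragraph, all operators and norms are those of $\bar h$. Let $\mathcal H\chi=-e^{-F}\dv(e^F\nabla\chi)$. Since $\bar h$ is complete, $\mathcal H$ is essentially self-adjoint on $C^\infty_c(B)\subset L^2(e^FdA_{\bar h})$. Given $\chi\in C_c^\infty(B)$, let $Y=e^FJ\nabla\chi$. Then $\dv_FY=0$, $\dv Y=dF(Y)$ and $\curl Y=-e^F\mathcal H\chi$. So \eqref{eq:yano} gives
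\begin{align*}
\int(\mathcal H\chi)^2e^FdA_{\bar h}&\geq\int\Big(2\mu|Y|^2+\big(dF(Y)+2dw(Y)\big)^2\\
&\qquad\qquad+2(m-2)\,dw(Y)^2\Big)e^{-F}dA_{\bar h}\\
&\geq2\mu\int\chi\,\mathcal H\chi\;e^FdA_{\bar h}.
\end{align*}
The spectrum of the non-negative operator $\mathcal H$ is therefore contained in $\{0\}\cup[2\mu,\infty)$. If $0$ belonged to it, then $0$ would be an eigenvalue, and its eigenfunction would be constant. This is impossible, because \eqref{eq:infinite} is infinite. Hence $\mathcal H\geq2\mu$.

In terms of $h$, this says that $\int|\nabla\chi|^2e^FdA_h\geq2\mu\int\om^{-2}\chi^2e^FdA_h$. Putting $\chi=e^{-F}\varphi$ and integrating by parts, we obtain
\[
\int\big(|\nabla\varphi|^2+\varphi^2\Delta_hF\big)d\nu=\int|\nabla\varphi-\varphi\nabla F|^2d\nu\geq2\mu\int(L+|W|^2)\varphi^2d\nu.
\]
Since $\Delta_hF=2\lambda-2K+m|W|^2$ by \eqref{eq:redF}, this is \eqref{eq:gap}.
\end{proof}

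We shall use the gap in the following form. Call a linear form on $\R{4}$ \emph{admissible} if its coefficient of $a_1$ is at least its coefficient of $a_2$.

\begin{proposition}\label{prop:mp}
Suppose that $B$ is non-compact and $\om$ is not constant. Let $\Lambda_1,\dots,\Lambda_N$ be admissible, and consider the function
\[
\Phi=\max\{0,-\Lambda_1(x),\dots,-\Lambda_N(x)\}
\]
on $B$. Suppose there is a constant $C>0$ such that, wherever $\Phi=-\Lambda_k(x)>0$,
\[
T_1(\Lambda_k)\geq0,\quad T_2(\Lambda_k)\geq0,\quad E(\Lambda_k)\geq0,\quad \Phi^2\leq C\big(E(\Lambda_k)+R^2\big).
\]
If $m=2$, suppose that the last inequality holds without the term $R^2$. Then $\Phi\equiv0$.
\end{proposition}
\begin{proof}
Put $\Psi=2(\Phi^2/C-R^2)_+$ if $m\geq3$, and $\Psi=2\Phi^2/C$ if $m=2$. We first show that
\begin{equation}\label{eq:sub}
\Delta_f\Phi\geq2(\lambda-K-\mu L)\Phi+\Psi
\end{equation}
weakly on $B$. Suppose $\Phi=-\Lambda_k(x)>0$ at $p$. In the notation of Lemma \ref{lem:system}, $a_{11}\geq a_1$ and $a_{11}+a_{22}=y$ near $p$. Since $\Lambda_k$ is admissible, the smooth function $-\Lambda_k(K,a_{11},a_{22},L)$ touches $\Phi$ from below at $p$. By \eqref{eq:system}, it satisfies \eqref{eq:sub} there. At points where $\Phi=0$, the zero function serves the same purpose. Locally, $\Phi$ is the maximum of a compact family of smooth functions, so it is semiconvex. Therefore \eqref{eq:sub} holds almost everywhere and in the sense of distributions.

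Let $\eta$ be Lipschitz with compact support in $B$. Testing \eqref{eq:sub} with $\eta^2\Phi$, and applying \eqref{eq:gap} to $\varphi=\eta\Phi$, we get
\begin{equation}\label{eq:cacc}
\int\eta^2\big(\Phi\Psi+(m-2)|W|^2\Phi^2\big)d\nu\leq\int\Phi^2|\nabla\eta|^2d\nu.
\end{equation}
The function $\Phi$ is locally bounded on $\M$, and $\Sigma$ has codimension at least three. Cutting off at distance $\epsilon$ from $\Sigma$ thus changes the right side by $O(\epsilon)$. So \eqref{eq:cacc} holds for all invariant Lipschitz functions $\eta$ with compact support in $\M$.

Take $\eta=\zeta^3$, where $0\leq\zeta\leq1$ and $|\nabla\zeta|\leq1$. Since $\Phi^2\leq C(\Psi+R^2)$, Young's inequality gives
\[
\int\zeta^6\Phi^3d\nu\leq C\int\big(9\zeta^4\Phi^2+\zeta^6\Phi R^2\big)d\nu\leq\frac12\int\zeta^6\Phi^3d\nu+C'\int(1+R^3)\,d\nu.
\]
Hence $\Phi\in L^3(\nu)\subset L^2(\nu)$. We may now let $\eta\to1$ in \eqref{eq:cacc}, with $\sup|\nabla\eta|\to0$. It follows that $\Phi\Psi$ and $(m-2)|W|\Phi$ vanish identically. If $m=2$, the first of these gives $\Phi\equiv0$. If $m\geq3$, the second does, by Remark \ref{rem:dense}.
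\end{proof}

\subsection{A family of cones}
This subsection is purely algebraic. We assume throughout it that $m\geq3$ and $0<s\leq1/3$, and we regard $y$, $\rho$, $d$ and $R$ as linear forms on $\R{4}$. Consider the admissible forms
\begin{align*}
\Lambda_1&=a_1+s\rho, & \Lambda_2&=a_1+s(\rho+y-K),\\
\Lambda_3&=(1+s)K+sm(y+s\rho), & \Lambda_4&=a_1+\mu L/2,
\end{align*}
and the closed cone
\[
\C_s=\{x\in\R{4}\,|\,a_1\leq a_2,\ L\geq0,\ \Lambda_k(x)\geq0\mbox{ for }k=1,\dots,4\}.
\]
By \eqref{eq:E},
\begin{equation}\label{eq:Ek}
\begin{aligned}
E(\Lambda_1)&=a_1^2+Kd+s\big(m|a|^2-\mu KL\big),\\
E(\Lambda_2)&=a_1^2+Kd+s\big((m+1)|a|^2-ma_1a_2\big),\\
E(\Lambda_3)&=(1+s)ma_1a_2+sm(1+sm)|a|^2-(1+s+s^2m)\mu KL,\\
E(\Lambda_4)&=a_1^2+Kd+\mu\big(|a|^2-KL\big)/2.
\end{aligned}
\end{equation}

On $\C_s$ we have $\rho\geq2\Lambda_4\geq0$. If $\rho=0$, then $a_1=\Lambda_1\geq0$, so $a_1=a_2=L=0$, and then $\Lambda_2,\Lambda_3\geq0$ forces $K=0$. Moreover,
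\[
(1+s)R=2\Lambda_3+m(1-s)(y+2s\rho+\rho),
\]
and $y+2s\rho\geq2\Lambda_1$. Consequently
\begin{equation}\label{eq:pos}
\rho>0\quad\mbox{and}\quad R>0\qquad\mbox{on }\C_s\setminus\{0\}.
\end{equation}

\begin{lemma}\label{lem:T}
If $x\in\C_s$ and $\Lambda_k(x)=0$, then $T_1(\Lambda_k)\geq0$ and $T_2(\Lambda_k)\geq0$ at $x$.
\end{lemma}
\begin{proof}
Write $\beta=-a_1$ and $T_i=T_i(\Lambda_k)$. The formulas for $T_i$ below come from \eqref{eq:table}.

\emph{The case $k=1$.} Here $\beta=s\rho\geq0$, and
\[
T_2=(1+s)(K-a_1)-s\mu(L-a_2)=(1+s)K+sma_2=\Lambda_3\geq0.
\]
From $\Lambda_4\geq0$ we have $\mu L\geq2\beta$. Hence $a_2\leq\rho-\beta$, that is, $sa_2\leq(1-s)\beta$. Then $\Lambda_3\geq0$ gives $K\geq-m(1-s)\beta$, and
\[
T_1=(1-s)\mu(L+\beta)+s(K-a_2)\geq(1-s)\beta\big((m+1)-sm-1\big)\geq0.
\]

\emph{The case $k=2$.} Here $\Lambda_1\geq0$ gives $K\geq y$, and
\[
T_1=\mu(L-a_1)+s(m+2)(K-a_2),\qquad T_2=\big(1+s(m+2)\big)(K-a_1).
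\]
If $a_1\leq0$, then $T_1\geq(\mu-s(m+2))\beta\geq0$. If $a_1>0$, then $\Lambda_2=0$ gives $s(K-a_2)\geq a_1$, and again $T_1\geq0$. Now suppose that $K<a_1$. Since $K\geq y$, we have $a_2<0$, and so $K<0$. From $\Lambda_2=0$,
\[
y+s\rho=a_2+s(K-y)<(1-s)a_2<0.
\]
This contradicts $\Lambda_3\geq0$. So $T_2\geq0$.

\emph{The case $k=3$.} Let $\{i,j\}=\{1,2\}$. Eliminating $K$ by means of $\Lambda_3=0$, we find
\begin{align*}
T_i&=m(1-s)\big((1+s)(a_j-K)+s\mu(L-a_i)\big)\\
&=m(1-s)(1+sm)(a_j+s\rho)\geq0.
\end{align*}

\emph{The case $k=4$.} Here $T_1=0$, $\mu L=2\beta\geq0$ and $\rho=a_2+\beta$. Since $s\leq1/3$, the inequality $\Lambda_1\geq0$ gives
\begin{equation}\label{eq:face4}
a_2\geq2\beta=\mu L.
\end{equation}
Since $y+s\rho\leq(1+s)a_2$, the inequality $\Lambda_3\geq0$ gives $K\geq-sma_2$. Thus
\[
T_2=K+\mu a_2-\beta\geq(2m/3-1)a_2-\beta\geq0.\qedhere
\]
\end{proof}

Each $\Lambda_k(\one)$ is positive. For $x$ with $a_1\leq a_2$ and $L\geq0$, put
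\[
\Phi_s(x)=\max\Big\{0,-\frac{\Lambda_1(x)}{\Lambda_1(\one)},\dots,-\frac{\Lambda_4(x)}{\Lambda_4(\one)}\Big\},\qquad \hat x=x+\Phi_s(x)\one.
\]
Then $\hat x\in\C_s$. We use a hat for quantities evaluated at $\hat x$. We say that $k$ is \emph{active} at $x$ if $\Phi_s(x)=-\Lambda_k(x)/\Lambda_k(\one)>0$, in which case $\Lambda_k(x)<0=\Lambda_k(\hat x)$. All the forms $T_i(\Lambda)$ vanish at $\one$, so Lemma \ref{lem:T} shows that
\begin{equation}\label{eq:Tactive}
T_1(\Lambda_k)\geq0\mbox{ and }T_2(\Lambda_k)\geq0\mbox{ at }x,\quad\mbox{if $k$ is active at $x$.}
\end{equation}
If $k=2$ is active, then $\hat K\geq\hat y$. Since $a_1^2+yd=a_2^2$, it follows from \eqref{eq:Ek} that
\begin{equation}\label{eq:two}
K\geq y+\Phi_s(x)\mbox{ and }E(\Lambda_2)\geq s|a|^2,\quad\mbox{if $2$ is active at $x$.}
\end{equation}

The next lemma will place the curvature in the cone $\C_{1/3}$. The one after it will allow us to decrease $s$.

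\begin{lemma}\label{lem:start}
Let $s=1/3$, and suppose that $x$ satisfies $a_1\leq a_2$, $L\geq0$ and $K\geq-mL/2$. If $k$ is active at $x$, then $E(\Lambda_k)\geq0$ and $\Phi_s^2\leq C(m)\big(E(\Lambda_k)+R^2\big)$ at $x$.
\end{lemma}
\begin{proof}
Write $t=\Phi_s(x)$ and $E=E(\Lambda_k)$. Since $2\mu/m\geq4/3$,
\begin{equation}\label{eq:KL}
-\mu KL\geq\tfrac43K^2\qquad\mbox{if }K\leq0.
\end{equation}

\emph{The cases $k=1$ and $k=4$.} In both, $\hat a_1\leq0$, so $0<t\leq-a_1$. It suffices to show that $E\geq\frac{5}{32}|a|^2$. If $K\leq0$, then \eqref{eq:KL} and the inequality $d^2\leq\frac32(2a_1^2+a_2^2)$ give
\[
E\geq a_1^2+|a|^2+Kd+\tfrac49K^2\geq2a_1^2+a_2^2-\tfrac9{16}d^2\geq\tfrac5{32}|a|^2.
\]
If $K>0$ and $k=1$, then $\hat\Lambda_2\geq0$ gives $\hat K\leq\hat y$, and so $K\leq a_2+\hat a_1\leq a_2$. Using $\Lambda_1(x)<0$, we find
\[
K(d-\mu L/3)\geq K(4a_2+a_1)/3\geq a_1a_2/3,
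\]
whence $E\geq\frac56|a|^2$. If $K>0$ and $k=4$, then \eqref{eq:face4} gives $\hat a_2\geq\mu\hat L\geq t$, and so $a_2\geq0$. Using $\Lambda_4(x)<0$, we find $K(d-\mu L/2)\geq Ka_2\geq0$, whence $E\geq|a|^2$.

\emph{The case $k=2$.} Since $R\geq2K+2my$, we have $t\leq K-y\leq R/2+(m+1)|y|$, and the claim follows from \eqref{eq:two}.

\emph{The case $k=3$.} Here $9\Lambda_3=12K+4my+m\mu L$, so $t\leq C(m)(\max\{-K,0\}+|y|)$. In terms of $y$ and $d$,
\[
E=\frac{m(m+9)}{18}\,y^2+\frac{m(m-3)}{18}\,d^2-\frac{m+12}{9}\,\mu KL.
\]
If $K\leq0$, then $E\geq y^2+K^2$ by \eqref{eq:KL}. If $K>0$, then $0<12K+m\mu L<-4my$, which implies $\mu KL\leq my^2/3$. Hence $E\geq m(m+3)y^2/54$. In both cases $t^2\leq C(m)E$.
\end{proof}

\begin{lemma}\label{lem:step}
If $x\in\C_s\setminus\{0\}$, $k\in\{1,3\}$ and $\Lambda_k(x)=0$, then $E(\Lambda_k)>0$ at $x$.
\end{lemma}
\begin{proof}
By \eqref{eq:pos}, $\rho>0$. Let $k=1$. Then $a_1=-s\rho<0$ and $\Lambda_3=(1+s)K+sma_2$, while $\Lambda_2\geq0$ gives $K\leq y$. Eliminating $L$, we have
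\[
E(\Lambda_1)=a_1^2+sm|a|^2+K(a_2+sy)=(1+sm)a_1^2+a_2\Lambda_3+sKa_1.
\]
If $K>0$, then $y$ and $a_2$ are positive, and so is the first expression. If $K\leq0$, then $\Lambda_3\geq0$ gives $a_2\geq0$, and the second expression is positive.

Let $k=3$. Put $u_i=a_i+s\rho\geq0$ and $v=y+s\rho$. Then
\begin{gather*}
K=-\frac{smv}{1+s},\qquad \mu L=(1+s)\rho-v,\\
a_1a_2=u_1u_2-s\rho v,\qquad |a|^2=v^2+s^2\rho^2-2u_1u_2.
\end{gather*}
Substituting in \eqref{eq:Ek}, we obtain
\[
E(\Lambda_3)=ms^3\rho^2+m(1-s)u_1u_2+m^2s^2\Big(\frac{v^2}{1+s}+s\rho v+s^2\rho^2-2u_1u_2\Big).
\]
Since $2u_1u_2\leq(u_1+u_2)^2/2=(v+s\rho)^2/2$, the last term is non-negative. So $E(\Lambda_3)\geq ms^3\rho^2>0$.
\end{proof}

\subsection{The sign of the curvature operator}
In dimension four, we shall use the following result in place of the cones $\C_s$.

\begin{theorem*}[Li, Ni and Wang {\cite[Section 3]{LNW}}]
A complete, non-flat, four-dimensional shrinking gradient Ricci soliton with non-negative isotropic curvature is covered by one of the standard solitons $S^4$, $\mathbb{CP}^2$, $S^2\times S^2$, $\R{2}\times S^2$ and $\R{}\times S^3$.
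\end{theorem*}

\begin{theorem}\label{thm:nonneg}
If $\om$ is not constant, then $g$ has non-negative curvature operator.
\end{theorem}
\begin{proof}
By Proposition \ref{prop:compact}, $B$ is non-compact, so Proposition \ref{prop:mp} is available.

Suppose first that $m=2$. Then $K+L\geq0$ by Lemma \ref{lem:apriori}. The form $y$ has $E(y)=|a|^2\geq y^2/2$ and $T_1(y)=T_2(y)=K+L-y$, which is positive where $y<0$. By Proposition \ref{prop:mp}, $y\geq0$. The self-dual and anti-self-dual diagonal blocks of the curvature operator both have eigenvalues $(K+L)/2$, $y/2$, $y/2$. So $g$ has non-negative isotropic curvature. All the solitons in the theorem just quoted have non-negative curvature operator, which settles this case.

Now let $m\geq3$, and let $I$ be the set of $s\in(0,1/3]$ such that $x\in\C_s$ at every point of $B$. It is closed in $(0,1/3]$. By Lemmas \ref{lem:apriori} and \ref{lem:start} and by \eqref{eq:Tactive}, Proposition \ref{prop:mp} applies to $\Phi_{1/3}(x)$. Hence $1/3\in I$.

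Let $s_0\in I$. We claim that, for all $s<s_0$ close enough to $s_0$, we have $E(\Lambda_k)\geq0$ at every point of $\C_{s_0}$ at which $k$ is active for the parameter $s$. The index $4$ is never active on $\C_{s_0}$, since $\Lambda_4$ does not depend on $s$. The index $2$ is covered by \eqref{eq:two}. If the claim failed for $k=1$ or $k=3$, there would be parameters $s_j\to s_0$ and unit vectors $x_j\in\C_{s_0}$ at which the corresponding $\Lambda_k$ and $E(\Lambda_k)$ are negative. A limit point of the $x_j$ would be a unit vector in $\C_{s_0}$ with $\Lambda_k=0$ and $E(\Lambda_k)\leq0$ for the parameter $s_0$. This contradicts Lemma \ref{lem:step}, and proves the claim.

By \eqref{eq:pos} and homogeneity, $\Phi_s\leq CR$ on $\C_{s_0}$. Together with the claim and \eqref{eq:Tactive}, this shows that Proposition \ref{prop:mp} applies to $\Phi_s(x)$. Thus $s\in I$ for all $s<s_0$ close to $s_0$. Since $I$ is closed, $\inf I=0$. Letting $s\to0$ in $\Lambda_1\geq0$ and $\Lambda_3\geq0$, we obtain $a_1\geq0$ and $K\geq0$. As $L\geq0$, the curvature operator is non-negative on $\M\setminus\Sigma$, and hence on $\M$.
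\end{proof}

\subsection{The classification}
Munteanu and Wang \cite[Theorem 2]{MW2} proved that a complete shrinking gradient Ricci soliton with non-negative sectional curvature and positive Ricci curvature is compact. B\"ohm and Wilking \cite{BW} proved that the normalized Ricci flow deforms a compact manifold with positive curvature operator to a space form. Together, these show that a complete, simply connected shrinking soliton of dimension at least three with positive curvature operator is a round sphere.

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\om$ is constant, then $\Sigma$ is empty and $\M$ is the Riemannian product $B\times S^m$. By \eqref{eq:red}, $B$ is a complete, simply connected, two-dimensional shrinking soliton. It is therefore the flat plane or a round sphere (\cite{H2}, \cite{BM}).

Suppose that $\om$ is not constant. By Theorem \ref{thm:nonneg}, $Rm\geq0$. By the strong maximum principle \cite[Lemma 8.2]{H1}, the kernel of $Rm$ is invariant under parallel translation. If it is trivial, $\M$ is a round sphere.

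Otherwise, choose $p\in B$ with $W(p)\neq0$. At least one of $K,a_1,a_2,L$ vanishes at $p$. If $\Lambda$ is any one that does, then the function on the left of \eqref{eq:system} has a minimum at $p$, and all the entries in the corresponding row of \eqref{eq:table} are non-negative there. Hence
\[
Q(\Lambda)=T_1(\Lambda)W_1^2=T_2(\Lambda)W_2^2=0\quad\mbox{at }p.
\]
In particular, $L=0$ implies $a=0$, and $K=0$ implies $a_1a_2=0$. So $a_1=0$ in every case, and it follows that $Ka_2=LW_1^2=KW_2^2=0$.

If $a_2=0$ as well, then also $LW_2^2=KW_1^2=0$. Thus $Rm$ vanishes at $p$, and $\M$ is flat. If $a_2>0$, then $K=0$ and $L>0$, so the kernel of $Rm$ at $p$ is $e_1\wedge T_p\M$. The holonomy group then preserves the line spanned by $e_1$. By de Rham's theorem $\M=\R{}\times N$, where $N$ is a complete, simply connected shrinking soliton with positive curvature operator. So $N$ is a round sphere.

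In each case, the radii and the potential are read off from \eqref{eq:sol}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:warp}]
(1) A Ricci soliton is real-analytic (see \cite{K2}). By Nomizu's theorem \cite{No}, local Killing fields on a connected open subset of a simply connected analytic Riemannian manifold extend globally. The algebra $\mathfrak{so}(m+1)$ of local Killing fields therefore extends to the universal cover. By completeness, it integrates to an action of $Spin(m+1)$. On an open set the isotropy algebra is conjugate to $\mathfrak{so}(m)$, so the cover is axially symmetric.

(2) The vertical part of \eqref{eq:sol} shows that $Rc(g_N)$ is a constant multiple of $g_N$. The equations for $h$, $\om$ and $f$ involve $N$ only through this constant and $m$. We may thus replace $N$ by the simply connected space form with the same dimension and Einstein constant, and $B$ by its universal cover. The result is again a complete shrinking soliton. Its potential is proper, so the space form is a sphere, and the new soliton is axially symmetric. If $\om$ were not constant, the preceding proof would show that $B\times S^m$ is diffeomorphic to $S^{m+2}$, $\R{m+2}$ or $\R{}\times S^{m+1}$. This is impossible, since these spaces have no homology in degree $m$.
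\end{proof}

\end{document}
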